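\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

\begin{document}

\title{Strain blowup in three-dimensional elastodynamics without shock formation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The known implosions of compressible media rest on a scaling symmetry of the constitutive law. Most elastic solids and real gases have no such symmetry, and it has been unclear whether their classical motions can reach zero volume, infinite strain, or a maximal density in finite time.

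We prove that they can. The result covers every isotropic hyperelastic material whose longitudinal waves are genuinely nonlinear along the dilations, with no growth or scaling assumption. The data are compactly supported, arbitrarily $C^2$-small perturbations of a state of rest, and the motion is $C^2$ before and after blowup, except at one point of space-time. In particular, every genuinely nonlinear gas admits $C^1$ implosions, and a hard-sphere gas can attain its packing density.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

A homogeneous hyperelastic body of unit reference density that fills $\RR^3$ moves according to
\begin{equation}\label{elast}
y_{tt}=\dv_x DW(\nabla y).
\end{equation}
Here $y(t,x)$ is the position of the particle $x$, and the stored energy $W$ is smooth on an open set $\mathcal O\subset\{F:\det F>0\}$. We take the material to be isotropic and frame indifferent, so that $\mathcal O$ and $W$ are invariant under left and right multiplication by rotations. Then $W$ is determined by the symmetric function
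\[\Phi(v_1,v_2,v_3)=W(\diag(v_1,v_2,v_3))\]
of the principal stretches. Subscripts on $\Phi$ denote partial derivatives. We consider radial motions,
\begin{equation}\label{radial}
y(t,x)=v(t,r)\,x,\qquad r=|x|.
\end{equation}
When $W$ depends only on $\det F$, \eqref{elast} is the Lagrangian form of the barotropic Euler system
\begin{equation}\label{euler}
\rho_t+\dv(\rho u)=0,\qquad (\rho u)_t+\dv(\rho u\otimes u)+\nabla\mathsf P(\rho)=0.
\end{equation}

A classical solution of a hyperbolic system can end in two ways \cite{majda}. Either the derivatives of the state become unbounded, or the state itself leaves every compact subset of the state space. For \eqref{elast} the first alternative is familiar. John \cite{john} proved breakdown at small strain for genuinely nonlinear materials, while under a null condition small smooth data give global solutions \cite{agemi,sid00}. The second alternative is the subject of this paper:
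\begin{quote}
\emph{Can a classical motion of an elastic medium, with no forces and no boundary, reach $\det\nabla y=0$ or $|\nabla y|=\infty$ in finite time, although these states have infinite energy density?}
\end{quote}
Control of the constraint $\det\nabla y>0$ is a recognized obstacle in the existence theory, even for radial motions \cite{ball,gmt}. The same question arises for a gas with a maximal density. In one dimension, invariant regions keep a hard-sphere gas away from that density \cite{bp}.

Three groups of earlier results bear on the question. Pericak-Spector and Spector \cite{pss} constructed cavitating solutions. These are weak solutions that branch off from a homogeneous state, and the classical solution with the same data stays at rest. Sideris \cite{sid22} found finite bodies surrounded by vacuum that collapse as a whole, for a class of scale-invariant energies. Closest to our work are the implosions of ideal gases, whose study goes back to Guderley \cite{gud}. Continuous examples were given in \cite{jt}, and smooth ones in \cite{mrrs,bcg,csv}; see \cite{crs} for the instability of the isentropic ones. All of these implosions are exactly or asymptotically self-similar, and they depend on the extra scaling symmetry of a power-law pressure. We know of no example for a solid with a stress-free state and positive shear modulus, for a gas with a maximal density, or for a pressure law without power-like behavior.

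Our starting point is the work of Jenssen \cite{jen} on the ideal gas. He takes the similarity exponent close to its trivial value, so that the blowup is weak, and selects the trajectory that makes the flow symmetric under time reversal. Barriers then show that this trajectory crosses both sonic lines at nodes. The result is an implosion that emits no shock. We show that the mechanism survives without any scaling symmetry of the material. Blowup can be made so weak that at each length scale the medium sees only a small acoustic wave on a uniform dilation. That dilation then drifts over infinitely many scales.

\subsection{Main result and outline}

Fix a background stretch $\lambda_0\in(0,\infty)$ and a target stretch $\lambda_*\in[0,\infty]$, $\lambda_*\ne\lambda_0$. Let $J$ be the open interval between them. We assume:
\begin{itemize}
\item[(H1)] $\lambda I\in\mathcal O$ and $\Phi_{11}(\lambda,\lambda,\lambda)>0$ for $\lambda\in J\cup\{\lambda_0\}$.
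\item[(H2)] For $\lambda\in J$, $\Phi_{111}(\lambda,\lambda,\lambda)$ is negative if $\lambda_*<\lambda_0$ and positive if $\lambda_*>\lambda_0$.
\end{itemize}
Thus longitudinal waves propagate, and the material stiffens in the direction of the target. Nothing is assumed about $W$ at $\lambda_*$.

\begin{theorem}\label{thm}
Assume {\rm(H1)--(H2)}. There is $R_0>0$ such that, for every $\eps>0$, \eqref{elast} has a radial solution on $[-1,1]\times\RR^3$ with the following properties.
\begin{itemize}
\item[(i)] It is of class $C^2$ except at $(t,x)=(0,0)$, it equals $\lambda_0x$ for $|x|\ge R_0$, and
\[\|y(-1,\cdot)-\lambda_0x\|_{C^2}+\|y_t(-1,\cdot)\|_{C^1}<\eps.\]
\item[(ii)] All three principal stretches tend to $\lambda_*$ as $(t,x)\to(0,0)$. In particular $\det\nabla y\to0$ if $\lambda_*=0$, and $|\nabla y|\to\infty$ if $\lambda_*=\infty$.
\item[(iii)] The functions $y$ and $y_t$ are continuous everywhere, $|y_t|<\eps$, and each $y(t,\cdot)$ is a homeomorphism. Momentum and energy are conserved, in the sense of distributions, across the singular point.
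\end{itemize}
Moreover:
\begin{itemize}
\item[(iv)] For each $\lambda\in J$ there are $t_0\in(-1,0)$ and a radial $C^\infty$ solution on $[-1,t_0]\times\RR^3$ that satisfies {\rm(i)} and has $\nabla y(t_0,0)=\lambda I$.
\end{itemize}
\end{theorem}

For example, the compressible Mooney--Rivlin energies
\[W=c_1|F|^2+c_2|\cof F|^2+c_3(\det F)^2-c_4\log\det F,\qquad c_i>0,\]
have $\Phi_{11}>0$ and $\Phi_{111}=-2c_4\lambda^{-3}$. They can therefore be compressed to zero volume, starting near any dilation. The Ogden energy
\[\Phi=\tfrac13(v_1^3+v_2^3+v_3^3)-\log(v_1v_2v_3)\]
has $\Phi_{11}>0$ and $\Phi_{111}=2-2\lambda^{-3}$. From its stress-free state $\lambda_0=1$, both $\lambda_*=0$ and $\lambda_*=\infty$ are reached. For gases we obtain the following.

\begin{theorem}\label{gas}
Let $0<\rho_0<\rho_*\le\infty$. Let $\mathsf P$ be smooth with $\mathsf P'>0$ on an open interval containing $[\rho_0,\rho_*)$, and let $\rho\mathsf P''+2\mathsf P'>0$ on $(\rho_0,\rho_*)$. Then there are compactly supported, arbitrarily $C^1$-small perturbations of $(\rho_0,0)$ at $t=-1$ for which \eqref{euler} has an energy-conserving radial solution on $[-1,1]\times\RR^3$ that is $C^1$ except at the origin of space-time, where $\rho\to\rho_*$.
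\end{theorem}

This includes the hard-sphere laws $\mathsf P=(\rho/(1-\rho))^\gamma$, $\gamma\ge1$, with $\rho_*=1$.

\begin{remark}
Two comments on the regularity class are in order.
\begin{itemize}
\item Linear focusing does not account for the theorems. In linear acoustics, Kirchhoff's formula bounds the solution on $[-1,1]\times\RR^3$ by the $C^1$ norm of its data. By {\rm(iv)}, the nonlinear analogue of this bound fails even for $C^\infty$ solutions.
\item The data in {\rm(i)--(iii)} are classical, but we do not claim that they are $C^\infty$. For ideal gases, \cite{mrrs,bcg,csv} give more in this respect.
\end{itemize}
\end{remark}

Section \ref{setup} reduces \eqref{elast} to a scalar wave equation and introduces an explicit similarity profile. We then prescribe the solution on a small sphere for all times and solve outward, with $r$ as the evolution variable. Section \ref{restrict} shows that the solution stays close to the profile. Section \ref{barriers} uses barriers to exclude shocks. In Section \ref{blowup} the sphere shrinks to a point and the theorems are proved. Section \ref{remarks} contains further comments.

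Besides the ideas from \cite{jen} described above, we use two classical devices. One is Lax's Riccati equation \cite{lax}. The other is the exchange of space and time in one-dimensional hyperbolic problems (see, e.g., \cite{li}).

\section{Characteristic variables and the similarity profile}\label{setup}

\subsection{The radial equation}

Put $p=rv_r$ and $q=rv_t$. The motion \eqref{radial} has velocity $qx/r$ and principal stretches $(v+p,v,v)$. Equation \eqref{elast} becomes $rv_{tt}=\partial_r\Phi_1+\frac2r(\Phi_1-\Phi_2)$, that is,
\begin{equation}\label{wave}
s(v,p)^2v_{tt}=v_{rr}+\frac{4p+h(v,p)}{r^2},
\end{equation}
where
\[s=\Phi_{11}^{-1/2},\qquad h=\frac{2}{\Phi_{11}}\big[\Phi_1-\Phi_2-(\Phi_{11}-\Phi_{12})p\big].\]
By the symmetry of $\Phi$, $h$ vanishes to second order at $p=0$. Also $s_p$ has the sign of $-\Phi_{111}$.

If $\lambda_*>\lambda_0$ we replace $v$ by $-v$. This preserves the form of \eqref{wave} and reverses the sign of $s_p$. So in both cases we are in the following situation:
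\begin{itemize}
\item $J=(\lambda_*,\lambda_0)$ with $-\infty\le\lambda_*<\lambda_0<\infty$;
\item $s>0$ and $h$ are smooth on a neighborhood of $(\lambda_*,\lambda_0]\times\{0\}$;
\item $h(v,0)=h_p(v,0)=0$, and $s_p(v,0)>0$ for $v\in J$.
\end{itemize}
We write $s_0(v)=s(v,0)$ and $U=|p|+|q|$. Equation \eqref{wave} is invariant under $t\mapsto-t$ and under $(t,r)\mapsto(Lt,Lr)$.

As an evolution in $r$, \eqref{wave} reads
\begin{equation}\label{side}
rv_r=p,\qquad rp_r=s^2rq_t-3p-h,\qquad rq_r=rp_t+q,
\end{equation}
and as an evolution in $t$ it reads
\begin{equation}\label{forw}
rv_t=q,\qquad rp_t=rq_r-q,\qquad s^2rq_t=rp_r+3p+h.
\end{equation}
These systems propagate the constraints $q=rv_t$ and $p=rv_r$, respectively. Both are strictly hyperbolic for $r>0$.

We use the standard $C^1$ theory of such systems \cite{horm,liyu}. Data of class $C^1$ with relatively compact range and bounded derivative have a unique local $C^1$ solution, with finite propagation speed. It is smooth if the data are, and it continues as long as its range stays relatively compact and its first derivatives stay bounded. On a compact interval of evolution it persists, and changes little in $C^1$, under small compactly supported $C^1$ changes of the data.

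\subsection{Characteristic variables}

Set
\[\partial_\pm=\partial_r\pm s\,\partial_t,\qquad X_\pm=r\partial_\pm,\qquad A=r^2(sv_{tt}-v_{tr}),\qquad B=r^2(sv_{tt}+v_{tr}).\]
The integral curves of $\partial_\pm$ are the $\pm$characteristics. Time reversal exchanges $X_+$ with $X_-$ and $A$ with $B$, and changes the sign of $q$. From \eqref{wave},
\begin{equation}\label{first}
\begin{gathered}
X_\pm v=p\pm sq,\qquad X_+q=q+B,\qquad X_-q=q-A,\\
X_+p=sB-3p-h,\qquad X_-p=sA-3p-h.
\end{gathered}
\end{equation}

We work in a fixed thin set $\mathcal N=\{(v,p,q):v\in J,\ U\le\omega_0(v)\}$, with $\omega_0>0$ continuous. It is chosen so that $s\le2s_0$ and $s_p>0$ on $\mathcal N$, and so that the functions $\ell$ and $G$ below are smooth near $\mathcal N$. \emph{The symbol $O(f)$ denotes a quantity bounded by $C(v)f$, where $C$ is a continuous function on $J$ that depends only on $s$ and $h$.}

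Let $\ell(v,p)=\int_0^ps(v,p')^{-1}dp'$, $a=q-\ell$ and $b=q+\ell$. By \eqref{first},
\begin{equation}\label{ab}
X_+a=2b-a+O(U^2),\qquad X_-b=2a-b+O(U^2).
\end{equation}
Differentiating \eqref{wave} in $t$ gives
\[\partial_+(sv_{tt}-v_{tr})=(\partial_-s)v_{tt}+r^{-2}(4p+h)_t.\]
Since $2sr^2v_{tt}=A+B$ and $2rp_t=B-A$, this says that
\begin{equation}\label{Aeq}
X_+A=2B+\frac{X_-s}{2s}(A+B)+\frac{h_p}2(B-A)+h_vq.
\end{equation}
The equation for $X_-B$ follows by time reversal. Here
\begin{equation}\label{Xs}
X_-s=ss_pA+e_-,\qquad X_+s=ss_pB+e_+,\qquad e_\pm=s_v(p\pm sq)-s_p(3p+h).
\end{equation}

\begin{lemma}\label{ric}
There is a smooth function $G(v,p,q)=O(U)$ such that, for smooth solutions of \eqref{wave}, $Y=s^{-1/2}A-G$ satisfies
\begin{equation}\label{riccati}
X_+Y=\kappa Y^2+f_1Y+f_0.
\end{equation}
The coefficients are smooth functions of $(v,p,q)$, and
\[\kappa=\tfrac12s^{1/2}s_p>0,\qquad f_1=O(U),\qquad f_0=-2s_0^{-1/2}q+O(U^2).\]
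\end{lemma}

\begin{proof}
By \eqref{Aeq}--\eqref{Xs}, the products $AB$ cancel in
\[X_+(s^{-1/2}A)=s^{-1/2}\big[\tfrac12s_pA^2-(s_vq+\tfrac12h_p)A+h_vq\big]+gB,\qquad g=s^{-1/2}\Big(2+\frac{e_-}{2s}+\frac{h_p}2\Big).\]
Let $G$ solve the linear noncharacteristic problem $G_q+sG_p=g$, $G|_{q=0}=0$. Then $G$, $G_v$ and $G_p$ are $O(|q|)$, and $G_q=2s_0^{-1/2}+O(U)$. By \eqref{first},
\[X_+G=gB+G_qq+G_v(p+sq)-G_p(3p+h)=gB+2s_0^{-1/2}q+O(U^2).\]
Subtract the two identities and insert $s^{-1/2}A=Y+G$.
\end{proof}

\subsection{The linear problem}

At a uniform dilation, and with $s_0$ normalized to $1$, \eqref{wave} linearizes to
\begin{equation}\label{lin}
w_{tt}=w_{rr}+\tfrac4rw_r.
\end{equation}
Let $\HH=\{(t,r):r\ge0\}\setminus\{(0,0)\}$. The function
\[\Psi(t,r)=\tfrac34\int_{-1}^1(1-\theta^2)\log|t+r\theta|\,d\theta\]
belongs to $C^1(\HH)$, is even in $t$, and has $\Psi(t,0)=\log|t|$. One computes $r\Psi_t=Q(t/r)$ and $r\Psi_r=P(t/r)$, where
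\begin{equation}\label{PQ}
Q(\xi)=\tfrac32\xi+\tfrac34(1-\xi^2)\log\Big|\frac{\xi+1}{\xi-1}\Big|,\qquad P(\xi)=1-\xi Q(\xi).
\end{equation}
The function $Q$ is continuous and solves the similarity ODE $(1-\xi^2)Q'=3-2\xi Q$ for $\xi\ne\pm1$. Hence $\Psi$ is a weak solution of \eqref{lin}.

We record that $Q$ is odd, $Q>0$ on $(0,\infty)$, $Q(1)=\frac32$ and $P(1)=-\frac12$. For $|\xi|>1$, $\xi Q$ and $\xi P$ are analytic functions of $1/\xi$, with values $1$ and $0$ at $\xi=\infty$. Fix $d\in(0,\frac12)$ such that
\[Q\ge\tfrac54\quad\text{and}\quad P+Q\ge\tfrac78\qquad\text{for }|\xi-1|\le d.\]

We need a uniqueness lemma and a maximum principle.

\begin{lemma}\label{liou}
Let $e$ be locally Lipschitz on $\HH\cap\{r<\bar r\}$ and solve \eqref{lin} weakly for $0<r<\bar r$. If $|\nabla e|\le C/(|t|+r)$, and $e(t,0)=0$ for $t\neq0$, then $e\equiv0$.
\end{lemma}

\begin{proof}
In the norm of $L^2(dt)$ we have $\|e_r(\cdot,r)\|\le Cr^{-1/2}$, and so $\|e(\cdot,r)\|\le Cr^{1/2}$. Let $f$ be the projection of $e$ onto time frequencies in $[-Z,Z]$. Then $(r^4f_r)_r=r^4f_{tt}$ and $\|f_{tt}\|\le Z^2\|f\|$. Both $r^4f_r$ and $f$ tend to $0$ as $r\to0$. Two integrations give
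\[\|f(r)\|\le Z^2\int_0^r r'\sup_{(0,r']}\|f\|\,dr'.\]
Thus $f=0$ for every $Z$.
\end{proof}

The \emph{triangle} of a point over the line $r=\delta$ is the region bounded by that line and by the two characteristics through the point.

\begin{lemma}\label{maxp}
Let $f_\pm$ be $C^1$ on a triangle over $r=\delta>0$, and put $|f|=\max(|f_+|,|f_-|)$. Suppose that $|f|\le K_0$ on the base and
\[\big|\partial_\pm f_\pm-\tfrac2r(f_\mp-f_\pm)\big|\le K_1|f|+K_2.\]
Then $|f|\le e^{K_1r}(K_0+K_2r)$ on the triangle.
\end{lemma}

\begin{proof}
Let $M(r)$ be the maximum of $|f|$ on the slice at $r$. If it is attained as $f_+=M(r)$, then $f_--f_+\le0$ at that point. Following the $+$characteristic backward, we see that the upper left Dini derivative of $M$ is at most $K_1M+K_2$. The other three cases are the same, and Gronwall's inequality applies.
\end{proof}

\subsection{Strategy and preliminary observations}

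We seek a solution of \eqref{wave} that, near each point, resembles a constant plus a small multiple $m(v)$ of $\Psi$. The function $m$ takes over the role of the small parameter in \cite{jen}.

\begin{definition}
Given a continuous $\omega:J\to(0,1)$, a \emph{rate function} is a smooth function $m$ on $J$ with
\[0<m\le\omega,\qquad |m'|\le\sqrt m.\]
\end{definition}

Rate functions exist for every $\omega$. Indeed, take $\sqrt m=\sum c_j\chi_j$, where $(\chi_j)$ is a locally finite, compactly supported partition of unity and the $c_j>0$ are small.

We require that $\omega(v)\le\dist(v,\partial J)$ and that $\omega\to0$ at both ends of $J$. For a fixed $\bar v\in J$, the function
\[\sigma(v)=\int_{\bar v}^v\frac{dv'}{m(v')}\]
then maps $J$ onto $\RR$. We shall decrease $\omega$ finitely many times, always independently of $m$. \emph{In particular we may assume any finite number of inequalities $C(v)m(v)^\theta\le1$ with $\theta>0$, and we do so without further comment.} This is why no assumption is needed at $\lambda_*$.

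From now on $m$, $s_0$ and $\sigma$ are evaluated at $v(t,r)$. Define the local similarity variable and the deviation from the profile by
\begin{equation}\label{dev}
\xi=\frac{t}{s_0r},\qquad \DD=(1+|\xi|)\Big(\Big|\frac pm-P(\xi)\Big|+\Big|\frac{s_0q}m-Q(\xi)\Big|\Big).
\end{equation}
Wherever $\DD\le\frac14$ we have, with an absolute constant $C_0$,
\begin{equation}\label{size}
|p|+s_0|q|\le\frac{C_0m}{1+|\xi|}.
\end{equation}
We take $\omega$ so small that \eqref{size} implies $(v,p,q)\in\mathcal N$. The inequality $\DD\le\frac14$ also gives
\begin{gather}
X_+\xi=1-\xi+O(m),\qquad |X_+m|\le2C_0m^{3/2},\label{Xxi}\\
s_0q\ge m\quad\text{and}\quad X_+v\ge\tfrac12m\qquad\text{where }|\xi-1|\le d,\label{cone}\\
\tfrac34\le(t\partial_t+r\partial_r)\sigma\le\tfrac54.\label{ray}
\end{gather}
For \eqref{Xxi}, use $X_+\xi=s/s_0-\xi-\xi(s_0'/s_0)X_+v$. For \eqref{ray}, use $tv_t=\xi s_0q$ and $P+\xi Q=1$.

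\subsection{Data on the unit sphere}\label{data}

Given $v_0\in J$, let $\eta=m(v_0)$. Let $\chi\in C_c^\infty(-1,1)$ satisfy $0\le\chi\le1$ and equal $1$ near $0$. Let $Q_\eta$ be the odd function given for $\xi\ge0$ by
\[Q_\eta=Q+\chi\big(\tfrac{\xi-1}\eta\big)\big(\tfrac32-Q\big),\]
and put $P_\eta=1-\xi Q_\eta$. These functions are smooth, with $|Q_\eta-Q|\le C\eta|\log\eta|$ and $|Q_\eta'|\le C|\log\eta|$. We prescribe
\begin{equation}\label{cauchy}
s_0q=mQ_\eta(\xi),\qquad p=mP_\eta(\xi)\qquad\text{on }r=1,\qquad v(0,1)=v_0.
\end{equation}
The first equation is an ODE for $v(\cdot,1)$. Its solution is global and even, and takes values in $[v_0,\lambda_0)$. For $\omega$ small we have $\DD\le\frac18$ on $r=1$.

On this line $s_0\xi_t=1+O(m)\in[\frac12,\frac32]$. Hence $dm^{-1/2}/d\xi$ is bounded by an absolute constant, and $m/\eta\in[\frac12,2]$ for $|\xi|\le2$. Differentiating \eqref{cauchy} in $t$, we obtain
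\begin{equation}\label{Ydata}
|A|+|B|+|Y|=O\Big(\frac{m|\log m|}{1+|\xi|}\Big)\qquad\text{on }r=1.
\end{equation}

We say that the smooth solution of \eqref{side}, \eqref{cauchy} is \emph{controlled up to $R$} if it exists on $\RR\times[1,R]$ and satisfies $v\in J$ and $\DD\le\frac14$ there. By uniqueness, $v$ is even in $t$.

\section{Restricting the rate function}\label{restrict}

\begin{proposition}\label{improve}
If $\omega$ is small enough, then every solution that is controlled up to $R$ satisfies $\DD\le\frac18$ on $\RR\times[1,R]$. The choice of $\omega$ does not depend on $m$, $v_0$ or $R$.
\end{proposition}

\begin{proof}
It suffices to find, for each compact $K\subset J$, a number $\omega_K>0$ such that $\DD\le\frac18$ at all points where $v\in K$ and $m(v)\le\omega_K$. We then arrange $\omega\le\omega_K$ on each member $K$ of a locally finite cover of $J$.

Suppose there is no such $\omega_K$. Then there are rate functions $m_k$, controlled solutions $v_k$, and points $z_k=(t_k,r_k)$ with $t_k\ge0$, such that
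\[\DD(z_k)>\tfrac18,\qquad c_k:=v_k(z_k)\to c\in K,\qquad \mu_k:=m_k(c_k)\to0.\]
Changing the unit of time, we may assume $s_0(c)=1$. Dilating $(t,r)$, we may assume $t_k+r_k=1$. Neither operation changes $\xi$ or $\DD$. Now $v_k$ is controlled on a strip $\Sigma_k=\RR\times[\delta_k,r_k]$, with the data \eqref{cauchy} on $r=\delta_k$. Along a subsequence, $(t_k,r_k,\delta_k)\to(\bar t,\bar r,\delta)$. Put
\[w_k=\frac{v_k-c_k}{\mu_k},\qquad\alpha_k=\frac a{\mu_kr},\qquad\beta_k=\frac b{\mu_kr}.\]

Fix $L\ge1$ and consider $\Sigma_k\cap\{L^{-1}\le|t|+r\le L\}$. Its part in $t\ge0$ is convex and contains $z_k$. As long as $|v_k-c_k|\le\mu_k^{3/4}$ along a segment from $z_k$, we have $m_k(v_k)/\mu_k=1+o(1)$, because $\sqrt{m_k}$ is $\frac12$-Lipschitz. Then \eqref{size} gives $|v_k-c_k|\le C_L\mu_k$. By continuity and evenness, this bound holds on the whole set for large $k$. Consequently, uniformly on each such set,
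\begin{equation}\label{conv}
\frac{m_k(v_k)}{\mu_k}\to1,\qquad s\to1,\qquad s_0\to1,\qquad|\nabla w_k|\le\frac{2C_0}{|t|+r}.
\end{equation}
By the definitions of $a,b$ and by \eqref{ab}, we also have
\begin{equation}\label{albe}
\begin{aligned}
\alpha_k&=-\partial_-w_k+o(1),&\qquad\partial_+\alpha_k&=\tfrac2r(\beta_k-\alpha_k)+o(1),\\
\beta_k&=\partial_+w_k+o(1),&\partial_-\beta_k&=\tfrac2r(\alpha_k-\beta_k)+o(1).
\end{aligned}
\end{equation}
The errors on the right are $O(\mu_k|\nabla w_k|^2)$, so they are uniform also for small $r$. We show that $\DD(z_k)\to0$, which is a contradiction.

\smallskip
\emph{Case 1: $\bar r=0$.} The triangle of $z_k$ over $r=\delta_k$ shrinks to $(1,0)$. On its base $\xi\to\infty$, and
\begin{equation}\label{base}
v_t=m\,\frac{\xi Q(\xi)}t,\qquad v_r=ms_0\,\frac{\xi P(\xi)}t.
\end{equation}
Hence $\alpha_k,\beta_k\to1$ on the base. Lemma \ref{maxp}, applied to $\alpha_k-1$ and $\beta_k-1$, gives the same limits at $z_k$. Thus $\xi s_0q/m=tv_t/m\to1$ and $\xi p/m\to0$ at $z_k$. Since $\xi(z_k)\to\infty$, we get $\DD(z_k)\to0$.

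\smallskip
\emph{Case 2: $\bar r>0$.} We first claim that, along a subsequence, $w_k-\Psi$ tends to a constant, uniformly on the sets above.

If $\delta>0$, then \eqref{conv} at $(0,\delta_k)$ shows that $\eta_k\to0$. So $\nabla w_k-\nabla\Psi\to0$ locally uniformly on $r=\delta_k$. This proves the claim when $\delta=\bar r$.

When $\delta<\bar r$, the Arzel\`a--Ascoli theorem gives an even, locally Lipschitz limit $w$ on $\HH\cap\{\delta\le r\le\bar r\}$. With $N(v,p)=\int_0^ps(v,p')^{-2}dp'$, equation \eqref{wave} has the divergence form
\begin{equation}\label{divform}
q_t-\partial_rN=r^{-1}\big[s^{-2}(3p+h)-N_vp\big].
\end{equation}
Divide by $\mu_k$ and note that $N/\mu_k=r\partial_rw_k+o(1)$. It follows that $w$ solves \eqref{lin} weakly. There are two possibilities.
\begin{itemize}
\item If $\delta=0$, then \eqref{base} gives $\partial_tw(t,0)=1/t$ for $t\ne0$. As $w$ is even, there is a single constant such that $e=w-\Psi-\text{const}$ vanishes on both halves of the axis.
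\item If $\delta>0$, choose the constant so that $e=0$ on $r=\delta$. When \eqref{divform} is tested up to $r=\delta_k$, the boundary term $N/\mu_k$ tends to $r\Psi_r$. So the extension of $e$ by zero to $r<\delta$ solves \eqref{lin} weakly.
\end{itemize}
In either case $|\nabla e|\le C/(|t|+r)$. Lemma \ref{liou} gives $e=0$, and the claim follows.

Next, \eqref{albe} implies
\[\partial_+(r^2\alpha_k-2rw_k)=-2w_k+o(1).\]
The same identity holds exactly along the lines $t-r=\text{const}$, with $\Psi+\text{const}$ and $\Psi_t-\Psi_r$ in place of $w_k$ and $\alpha_k$. The $+$characteristic through $z_k$ converges to such a line.

Integrate along it from $r=\delta_k$ if $\delta>0$, and from a small $r=\epsilon$ if $\delta=0$. At the lower end, $r^2(\alpha_k-\Psi_t+\Psi_r)$ tends to zero in the first case and is bounded by $C\epsilon$ in the second. Letting $k\to\infty$ and then $\epsilon\to0$, we find that $\alpha_k(z_k)\to(\Psi_t-\Psi_r)(\bar t,\bar r)$. The time-reversed argument gives $\beta_k(z_k)\to(\Psi_t+\Psi_r)(\bar t,\bar r)$. Since $\xi(z_k)\to\bar t/\bar r$, we again get $\DD(z_k)\to0$.
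\end{proof}

\section{Barriers and existence outside a sphere}\label{barriers}

Equation \eqref{riccati} can blow up only through $Y\to+\infty$. By \eqref{Xxi}, the $+$characteristics are drawn toward $\xi=1$, and there the source $f_0$ is negative by \eqref{cone}. The following barriers exploit this. Let
\[\varphi(\xi)=\big(1+(\xi-1)^2\big)^{-1/2},\]
which is comparable to $(1+|\xi|)^{-1}$.

\begin{lemma}\label{barrier}
Every controlled solution satisfies
\begin{equation}\label{Ybounds}
-m^{1/3}\varphi<Y<m^{2/3}\varphi.
\end{equation}
\end{lemma}

\begin{proof}
The inequalities hold on $r=1$ by \eqref{Ydata}, and every $+$characteristic can be traced back to $r=1$. So it suffices to exclude a first contact along a characteristic. We have $U=O(m\varphi)$, and \eqref{Xxi} gives
\[X_+(m^\theta\varphi)=m^\theta\varphi\,\big(1-\varphi^2+O(m^{1/2})\big),\qquad\theta=\tfrac13,\tfrac23.\]

At a point where $Y=-m^{1/3}\varphi$, Lemma \ref{ric} and $\varphi+1-\varphi^2\ge1$ give
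\begin{align*}
X_+(Y+m^{1/3}\varphi)&=\varphi\big[\kappa m^{2/3}\varphi+m^{1/3}(1-\varphi^2)+O(m^{5/6})\big]\\
&\ge\varphi\big[\min(\kappa,1)\,m^{2/3}+O(m^{5/6})\big]>0.
\end{align*}

At a point where $Y=m^{2/3}\varphi$,
\[X_+(m^{2/3}\varphi-Y)=m^{2/3}\varphi(1-\varphi^2)+2s_0^{-1/2}q+O(m^{7/6}\varphi).\]
If $|\xi-1|\le d$, this is positive because $s_0q\ge m$. If $|\xi-1|>d$, it is positive because $1-\varphi^2\ge d^2/(1+d^2)$ and $q=O(m\varphi)$.
\end{proof}

Since $B(t,r)=A(-t,r)$, the lemma gives $U+|A|+|B|=O(m^{1/3}/(1+|\xi|))$. We use \eqref{wave} to estimate $v_{rr}$ and absorb the constants. Then, with $\nabla=(\partial_t,\partial_r)$,
\begin{equation}\label{C2}
(|t|+r)\big(|\nabla v|+r|\nabla^2v|\big)\le m^{1/4}.
\end{equation}

\begin{proposition}\label{exterior}
For every $v_0\in J$, the solution of \eqref{side}, \eqref{cauchy} is controlled up to every $R$.
\end{proposition}

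\begin{proof}
We first examine large $|t|$. Suppose that the solution exists on $\RR\times[1,R']$, with relatively compact range and bounded first derivatives. In this paragraph constants may depend on the solution. Put $m_1(t)=m(v(t,1))$. By \eqref{base}, for large $|t|$ we have $|m_1'|\le Cm_1/|t|$ and
\[|p|+|A|+|B|\le Cm_1(t)/t^2\]
on $r=1$. The equations for $X_+p$, $X_+A$ and $X_-B$ can be read as a linear homogeneous system for $(p,A,B)$ with bounded coefficients, because $|h|+|h_v|\le C|p|$. So the same bound holds for $1\le r\le R'$. Hence $v$ and $v_t$ differ from their values at $(t,1)$ by at most $Cm_1/t^2$. Since $m\le\dist(\cdot,\partial J)$ and $|m'|\le1$, it follows that $v\in J$ for large $|t|$, and that $\DD\to0$ as $|t|\to\infty$, uniformly for $1\le r\le R'$.

Now let $R$ be the supremum of the radii up to which the solution is controlled, and suppose $R<\infty$. By \eqref{size}, $|r\partial_r\sigma|\le C_0$. So $(v,p,q)$ stays in a compact subset of the domain of the coefficients, and its first derivatives are bounded by \eqref{C2}. The solution therefore extends past $R$. On $r=R$ we have $v\in J$, since $\sigma$ is finite, and $\DD\le\frac18$ by Proposition \ref{improve}. By the first paragraph, and by continuity on bounded $t$-intervals, the solution is controlled up to a larger radius. This is a contradiction.
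\end{proof}

\section{Blowup solutions that are classical away from one point}\label{blowup}

\subsection{Shrinking the sphere}

Let $v_0$ tend to $\lambda_*$ along a sequence. By \eqref{ray}, the corresponding solutions take the value $\bar v$ at points $(0,1/\delta_n)$ with $\delta_n\to0$. After a dilation we have solutions $v_n$ on $\{r\ge\delta_n\}$ with $v_n(0,1)=\bar v$. They satisfy $\DD\le\frac14$, \eqref{Ybounds} and \eqref{C2}.

We check that $\sigma(v_n)$ is bounded on compact subsets of $\HH$, uniformly in $n$. Put $\tau=s_0r$. By \eqref{size},
\[|\tau_t|\le\tfrac12,\qquad r\tau_r\ge\tfrac12\tau,\qquad|\partial_t\sigma|\le\frac{C_0}{\tau+|t|},\qquad|r\partial_r\sigma|\le\frac{C_0\tau}{\tau+|t|}.\]
On $r=1$ we have $\tau+|t|\ge s_0(\bar v)$, which bounds $\sigma$ there for bounded $t$. The last inequality extends the bound to compact subsets of $\{r>0\}$. For $r\le1$ and $t\ne0$ we have $\tau(t,r)\le r^{1/2}\tau(t,1)$. Hence $|\partial_r\sigma|\le C_0\tau(t,1)r^{-1/2}/|t|$, which is integrable at $r=0$.

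By \eqref{C2}, a subsequence converges to a locally Lipschitz function $v:\HH\to J$. The convergence is locally uniform on $\HH$ and holds in $C^1_{\rm loc}(\{r>0\})$. The limit is even in $t$ and satisfies $\DD\le\frac14$. Integrating \eqref{ray} along rays from the unit half-circle, and passing to the limit in \eqref{base}, we get
\begin{equation}\label{limits}
\lim_{|t|+r\to0}v=\lambda_*,\qquad\lim_{|t|+r\to\infty}v=\lambda_0,\qquad t\,\partial_tv(t,0)=m(v(t,0)).
\end{equation}

\subsection{Regularity away from the axis}

The second derivatives of $\Psi$ are unbounded at $t=\pm r$. The nonlinearity removes this singularity.

\begin{lemma}\label{offaxis}
The sequence $v_n$ converges to $v$ in $C^2_{\rm loc}(\{r>0\})$.
\end{lemma}

\begin{proof}
Let $z_n\to z=(t_z,r_z)$ with $r_z>0$. It suffices to show that $Y_n(z_n)$ has a limit that depends only on $z$. Indeed, $Y_n$ then converges locally uniformly, and so do $A_n$, $B_n$ and all second derivatives of $v_n$.

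Let $\gamma$ be the $+$characteristic of $v$ through $z$. It is unique because $s$ is locally Lipschitz. It exists for $0<r\le r_z$, because \eqref{size} and \eqref{Xxi} bound $\sigma$ and $\xi$ along it on compact $r$-intervals. The characteristics of $v_n$ through $z_n$ converge to $\gamma$ on such intervals. By \eqref{riccati} and \eqref{Ybounds}, every subsequence of $Y_n$ along these curves has a further subsequence converging to a solution of
\begin{equation}\label{limric}
r\frac{dZ}{dr}=\kappa Z^2+f_1Z+f_0,\qquad-m^{1/3}\varphi\le Z\le m^{2/3}\varphi,\qquad0<r\le r_z,
\end{equation}
with coefficients evaluated along $\gamma$. We prove that \eqref{limric} has only one solution. The difference of two solutions satisfies
\begin{equation}\label{diff}
r\frac d{dr}(Z_1-Z_2)=\big[\kappa(Z_1+Z_2)+f_1\big](Z_1-Z_2).
\end{equation}

\emph{Case 1: $|\xi-1|>d$ somewhere on $\gamma$.} The error in the first equation of \eqref{Xxi} is at most $d/2$. So $|\xi-1|\ge cr^{-1/2}$ for small $r$, and $\varphi\le Cr^{1/2}$. By \eqref{size}, $v$ stays in a compact subset of $J$ along $\gamma$. The bracket in \eqref{diff} is therefore integrable with respect to $dr/r$, and $Z_1-Z_2\to0$ as $r\to0$. Hence $Z_1=Z_2$.

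\emph{Case 2: $|\xi-1|\le d$ on all of $\gamma$.} By \eqref{cone}, $v\to\lambda_*$ as $r\to0$. So $m\to0$, and every solution of \eqref{limric} tends to $0$. Put $\zeta=m^{-2/3}Z$, so that $\zeta\le1$. Wherever $\zeta\ge-1$, \eqref{Xxi} and \eqref{cone} give
\[r\frac{d\zeta}{dr}\le-2s_0^{-3/2}m^{1/3}+O(m^{1/2})\le-m^{1/2}.\]
Also $|X_+m^{-1/2}|\le C_0$, so that $m^{-1/2}\le C+C_0|\log r|$ and $\int_0m^{1/2}\,dr/r=\infty$. If $\zeta>-1$ at some point, it would follow that $\zeta\to+\infty$ as $r\to0$, which is impossible. Thus $Z\le-m^{2/3}$ on $\gamma$.

The bracket in \eqref{diff} is then at most $-2\kappa m^{2/3}+O(m)\le0$. So $|Z_1-Z_2|$ is nonincreasing in $r$ and tends to $0$ as $r\to0$. Again $Z_1=Z_2$.
\end{proof}

\subsection{Regularity at the axis}

By \eqref{C2}, $s(v,p)$ is locally Lipschitz on $\HH$. For $t_1<0$, let $\Gamma_{t_1}$ be the $-$characteristic of $v$ that starts at $(t_1,0)$. It exists for all $r$, since by \eqref{limits} $s$ is bounded above and below on $\{t\le t_1\}$. Let $\Omega_{t_1}\subset\HH$ be the region strictly to the past of $\Gamma_{t_1}$.

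\begin{lemma}\label{axis}
The function $v(t,|x|)$ is $C^\infty$ where $(t,|x|)\in\Omega_{t_1}$.
\end{lemma}

\begin{proof}
Consider the triangles of $v_n$ over $r=\delta_n$ with apex in a given compact subset of $\Omega_{t_1}$. For large $n$ they lie in a fixed compact subset of $\HH\cap\{t<0\}$. Put $S_+=A/r^2$ and $S_-=B/r^2$. By \eqref{Aeq}--\eqref{Xs},
\[\partial_\pm S_\pm=\tfrac2r(S_\mp-S_\pm)+\tfrac12s_p\,(rS_\pm)(S_++S_-)+L_\pm.\]
Here $L_\pm$ is affine in $(S_+,S_-)$, with coefficients that are smooth in $(r,v,v_t,v_r)$ up to $r=0$. The functions $\nabla v_n$ and $rS_\pm$ are bounded by \eqref{C2}. On the bases of the triangles, all $t$-derivatives of $S_\pm$ are bounded, by \eqref{base} and the analyticity of $\xi Q$ and $\xi P$ in $1/\xi$. Lemma \ref{maxp} therefore bounds $S_\pm$ uniformly in $n$.

Differentiate the system $j$ times in $t$. The singular coupling is unchanged. The other terms are affine in $\partial_t^jS_\pm$, with coefficients controlled by the $t$-derivatives of lower order. By induction and Lemma \ref{maxp}, all $\partial_t^jS_\pm$ are bounded uniformly in $n$. So all $t$-derivatives of $v$ and $v_r$ are locally bounded in $\Omega_{t_1}$.

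Now $F=s^2v_{tt}-h/r^2$ is a smooth function of $(r,v,v_r,v_{tt})$, and \eqref{wave} gives
\[\frac{v_r}r=\int_0^1\theta^4F(t,\theta r)\,d\theta,\qquad v_{rr}=F-\frac{4v_r}r.\]
Induction on the number of $r$-derivatives shows that $v$ is smooth up to $r=0$, with $v_r(t,0)=0$.

Suppose that the odd Taylor coefficients of $v$ at $r=0$ vanish below some odd order $k\ge3$. Then $F$ is even in $r$ up to terms of order $r^k$. Comparing the coefficients of $r^{k-2}$ in $v_{rr}+4v_r/r=F$, we see that the coefficient of order $k$ vanishes too. So all odd coefficients vanish, and $v(t,|x|)$ is smooth.
\end{proof}

By Lemmas \ref{offaxis} and \ref{axis} and evenness in $t$, the function $v(t,|x|)$ is $C^2$ on $\RR^4\setminus\{0\}$. It solves \eqref{wave} and satisfies \eqref{C2} and \eqref{limits}.

\subsection{Proof of parts (i)--(iii) of Theorem \ref{thm}}\label{main}

We undo the reflection $v\mapsto-v$ if it was made. Let $M(v)\ge1$ be a smooth function on $J$ that dominates $v$, $|W|$, $|DW|$ and $1/\det\nabla y$ for the states in $\mathcal N$. We decrease $\omega$ so that $|M'|\omega\le M/2$, and choose a rate function $m<\eps^4$. By \eqref{ray},
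\begin{equation}\label{growth}
M(v)\le C(|t|+r)^{-5/8}\qquad\text{near the origin.}
\end{equation}

Let $v^L(t,r)=v(Lt,Lr)$. By \eqref{limits}, \eqref{C2} and the vanishing of $\omega$ at $\lambda_0$, we have $v^Lx\to\lambda_0x$ in $C^2_{\rm loc}(\RR^4\setminus\{0\})$ as $L\to\infty$.

Put $\bar c=2/s_0(\lambda_0)$, $R_1=2+4\bar c$ and $R_0=R_1+2+2\bar c$. At $t=-1$, multiply $v^L-\lambda_0$ and $v^L_t$ by a fixed smooth cutoff that equals $1$ for $r\le R_1$ and $0$ for $r\ge R_1+1$. For large $L$, system \eqref{forw} with these data has a $C^1$ solution on
\[\{-1\le t\le1,\ r\ge1+\bar c(t+1)\}.\]
This solution is $C^1$-close to $(\lambda_0,0,0)$, so its characteristic speeds are less than $\bar c$. It therefore agrees with $v^L$ for $r\le R_1-\bar c(t+1)$, and with $\lambda_0$ for $r\ge R_0-1$. The overlap with $v^L$ has width at least $1$ at each time. Gluing the two solutions there gives a motion $y$ that satisfies (i) when $L$ is large.

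Near the origin $y=v^Lx$. There $v\to\lambda_*$, and $|p|,|q|\le m^{1/4}\to0$. This gives (ii) and the continuity of $y_t$. The bound $|y_t|<\eps$ follows from $m<\eps^4$ and the smallness of the outer solution. By \eqref{growth}, $y$ is continuous. Since $(rv)_r=v+p>0$, each $y(t,\cdot)$ is a homeomorphism.

Finally, the conservation laws for momentum and energy hold classically off the origin. By \eqref{growth}, their densities and fluxes are bounded by $C(|t|+r)^{-5/8}$ near it. Their flux through a small sphere in $\RR^4$ thus tends to zero, so they hold in the sense of distributions. This proves (iii).

\subsection{Proof of part (iv) of Theorem \ref{thm}}

By \eqref{limits}, for large $L$ there is $t_0\in(-1,0)$ with $v^L(t_0,0)=\lambda$. Choose $t_0<t_1<t_2<0$. Let $r=r_i(t)$ describe the characteristic $\Gamma_{t_i}$ of $v^L$. For $t\ge-1$ we have $r_i(t)\le1+\bar c$, so these curves lie in the region where $y=v^Lx$. By Lemma \ref{axis}, $y$ is smooth for $r<r_2(t)$.

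Approximate the data of $y$ in $C^2\times C^1$ by smooth radial data that are unchanged for $r\le r_1(-1)$ and for $r\ge R_1+2$. By finite propagation speed, the change affects only the region $r\ge r_1(t)$. For $t\le t_0$ this region lies in $r\ge r_1(t_0)>0$, where the $C^1$ theory of \eqref{forw} applies. So for a close enough approximation the new solution exists and is smooth on $[-1,t_0]$. It satisfies (i) and equals $y$ for $r\le r_1(t)$. In particular its gradient at $(t_0,0)$ is $\lambda I$. \qed

\subsection{Proof of Theorem \ref{gas}}

Take $W(F)=\mathcal E(\det F)$, where $\mathcal E'(\nu)=-\mathsf P(\rho_0/\nu)/\rho_0$. With $\rho=\rho_0/\lambda^3$ we find
\[\Phi_{11}(\lambda,\lambda,\lambda)=\lambda^{-2}\mathsf P'(\rho),\qquad\Phi_{111}(\lambda,\lambda,\lambda)=-\lambda^{-3}\big(\rho\mathsf P''(\rho)+2\mathsf P'(\rho)\big).\]
So (H1)--(H2) hold with $\lambda_0=1$ and $\lambda_*=(\rho_0/\rho_*)^{1/3}$.

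Let $y$ be the motion from Theorem \ref{thm}. At the point $(t,y(t,x))$, define $\rho=\rho_0/\det\nabla y$ and $u=y_t$. These fields form a $C^1$ solution of \eqref{euler} off the origin. They have the stated data, and $\rho\to\rho_*$ at the origin.

In Section \ref{main} we may let $M$ dominate $\rho$, $|\mathsf P|$ and $\rho|W|$ as well. Since $|y|\le r$ near the origin, \eqref{growth} bounds the Eulerian densities and fluxes by $C(|t|+|y|)^{-5/8}$. Mass, momentum and energy are therefore conserved across the origin. \qed

\section{Additional remarks}\label{remarks}

\subsection{Blowup rates}

By \eqref{limits}, the stretch at the center obeys $tv_t=m(v)$, and $m$ is an arbitrary rate function. One material thus has an infinite-dimensional family of blowup laws, including arbitrarily slow ones. In contrast to the self-similar flows of \cite{jen,mrrs,bcg}, the velocity stays continuous and small while the density blows up.

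\subsection{The role of genuine nonlinearity}

Hypothesis (H2) enters only through the inequality $\kappa>0$. Near $\xi=1$, equation \eqref{riccati} is approximately
\[X_+Y=\kappa Y^2-3s_0^{-3/2}m.\]
Its two real equilibria are the counterparts of the two slopes at the sonic nodes in \cite{jen}. With the opposite sign of $\kappa$ they disappear, and our argument gives nothing. In particular, it does not produce vacuum in a gas with $\rho\mathsf P''+2\mathsf P'>0$. We also leave open which materials can reach $\lambda_*$ from $C^\infty$ data. Part (iv) of Theorem \ref{thm} shows that such data come arbitrarily close.

\end{document}
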